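\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Rb}{\mathbb R}\newcommand{\Zb}{\mathbb Z}\newcommand{\Eb}{\mathbb E}
\newcommand{\Dc}{\mathcal D}\newcommand{\Gc}{\mathcal G}\newcommand{\Hc}{\mathcal H}
\newcommand{\Ec}{\mathcal E}\newcommand{\Tc}{\mathcal T}\newcommand{\Qc}{\mathcal Q}
\newcommand{\Us}{\mathscr U}\newcommand{\Ls}{\mathscr L}
\newcommand{\Op}{\mathrm{Op}}\newcommand{\tm}{\mathsf t}\newcommand{\vx}{\mathbf x}
\newcommand{\app}{\mathrm{app}}\newcommand{\ini}{\mathrm{in}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[The inhomogeneous wave kinetic equation]{Derivation of the inhomogeneous wave kinetic equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

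\begin{abstract}
We derive the space-inhomogeneous wave kinetic equation from the cubic nonlinear Schr\"odinger equation on $\Rb^3$. The data are Gaussian, have size one, and are modulated on the scale $\alpha^{-2}$ of the mean free path, where $\alpha\to0$ is the strength of the nonlinearity. The approximation holds, with a power rate, for as long as the kinetic solution stays in the Schwartz class. No noise is added and the nonlinearity is not modified.

The main difficulty is the mean field, which turns a change of density into a change of phase $\alpha^{-1}$ times larger. We show that a change of phase acts back on the density with strength $o(\alpha)$, so that this feedback is stable.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Boltzmann equation balances two effects: particles stream along straight lines, and they collide. Lanford's theorem \cite{Lan} obtains both from Newton's laws. Wave turbulence theory predicts an equation of the same shape for weakly nonlinear waves, in which packets move at the group velocity and exchange energy through resonances. This form of the wave kinetic equation, with its transport term, is the one used for heat conduction and for ocean waves \cite{Spohn}. It is also where any hydrodynamic limit has to start.

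For the cubic Schr\"odinger equation, Deng and Hani \cite{DH1,DH2,DH3} derived the collision term, starting from translation invariant ensembles on a large torus. In this paper we derive the full equation, on the whole space and in the physical dimension.

\subsection{Statement of the main result}
\subsubsection{The microscopic system}
Consider
\begin{equation}\label{nls}\tag{NLS}
i\partial_tu+\tfrac12\Delta u=\alpha|u|^2u,\qquad x\in\Rb^3,\quad0<\alpha\ll1 .
\end{equation}
Set $L=\alpha^{-2}$. This is both the kinetic time and the mean free path. Measures in frequency space are normalized by $(2\pi)^{-3}$, and for a symbol $b(y,k)$ we write
\[\Op(b)u(x)=\int e^{ik\cdot x}\,b(x/L,k)\,\widehat u(k)\,dk .\]
Given a Schwartz function $\psi$ on $\Rb^6$ and a complex white noise $\xi$ on $\Rb^3$, the data are
\begin{equation}\label{dat}\tag{DAT}
u_\ini=\Op(\psi)\xi .
\end{equation}
Near the point $x=Ly$ this is almost a stationary Gaussian field with spectrum $f_\ini(y,k)=|\psi(y,k)|^2$. It is almost surely Schwartz, so the solution is global.

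\subsubsection{The kinetic equation}
Write $f_1=f(y,k+a)$, $f_2=f(y,k+a+b)$ and $f_3=f(y,k+b)$. The wave kinetic equation is
\begin{equation}\label{wke}\tag{WKE}
(\partial_t+k\cdot\nabla_y)f=4\pi\int\delta(a\cdot b)\,(f_1f_2f_3-ff_2f_3+ff_1f_3-ff_1f_2)\,da\,db ,
\end{equation}
with $f(0)=f_\ini$. Here $a\cdot b=0$ expresses conservation of energy.

\subsubsection{The main result}
\begin{thm}\label{main}
Let $\tau>0$ be any time such that \eqref{wke} has a solution $f\in C([0,\tau];\mathcal S(\Rb^6))$. Let $u$ solve \eqref{nls} with data \eqref{dat}, and let $\nu=10^{-4}$. Then, as $\alpha\to0$,
\[\sup_{t\le\tau}\big\|\,\Eb\big[u(Lt)\otimes\overline{u(Lt)}\big]-\Op(f(t))\big\|_{L^2\to L^2}=O(\alpha^\nu).\]
Moreover, for every Schwartz function $\varphi$,
\[\sup_{t\le\tau}\ \Eb\,\Big|L^{-3}\big\langle u(Lt),\Op(\varphi)u(Lt)\big\rangle-\int\varphi\,f(t)\,dy\,dk\Big|=O(\alpha^\nu).\]
\end{thm}
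Neither $\psi$ nor $\tau$ is assumed small. The second statement says that the Wigner transform of a single realization converges in probability. The theorem says nothing about times after a singularity of $f$.

\subsection{Comments on Theorem \ref{main}}
\subsubsection{Background work}
Lukkarinen and Spohn \cite{LS} reached the kinetic time in equilibrium on the lattice. Out of equilibrium, after results on shorter times such as \cite{BGHS,CG}, the homogeneous equation was derived for short kinetic times in \cite{DH1,DH2}, and on its whole lifespan in \cite{DH3}. For hard spheres the corresponding long time theorem, with transport, is due to Deng, Hani and Ma \cite{DHM}.

Less is known for inhomogeneous waves. Ampatzoglou, Collot and Germain \cite{ACG} treat a quadratic model up to a small power below the kinetic time. Hannani, Rosenzweig, Staffilani and Tran \cite{HRST} reach the kinetic time for a three-wave lattice model with noise. Hani, Shatah and Zhu \cite{HSZ} treat a Schr\"odinger equation with Wick renormalized nonlinearity. We know of no published derivation of \eqref{wke} from \eqref{nls} itself.

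\subsubsection{The mean field}
The nonlinearity contains the potential $2\alpha\Eb|u|^2$, which rotates phases by about $\alpha^{-1}$ in a kinetic time. In the homogeneous problem it is constant and can be gauged away. Here it depends on position. Effects of this kind, faster than the collisions, were flagged as an obstacle in \cite{MLL}.

More seriously, the mean field reacts to the solution. A small change of the density is amplified by $\alpha^{-1}$ into a change of the phases, and this in turn changes the density. The loop is stable only if the last step has strength $o(\alpha)$. An error $O(\alpha^c)$ in the kinetic approximation is therefore not enough: we have to compute the density to accuracy $o(\alpha)$, in the presence of a rough complex potential.

\subsection{A sketch of the proof}
We expand $u$ around a damped linear flow, in a parameter $z$, and show that the series behaves as if its radius of convergence exceeded one. Each interaction is split into a \emph{soft} part, which transfers momentum at most about $\alpha$, and a \emph{hard} part. Graphs made of hard interactions are summed by solving a Dyson equation (Section \ref{blobs}). This rests on a rigidity theorem for its skeletons (Section \ref{skel}), which we prove with operator norms, because the large phases rule out lattice point counting. The soft interactions then form a convergent expansion of their own (Section \ref{soft}). A stability argument concludes (Section \ref{endgame}).

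Several ideas are borrowed. Skeleton expansions are those of \cite{Wyld,MSR}, the damped series is a Wild sum \cite{Wild}, and self-consistent renormalization is used for random Schr\"odinger operators in \cite{ESY,BDH}. Bounding graphs by flattenings of tensors comes from \cite{DNY}. Our ordering of skeletons is modelled on the molecule reduction of \cite{DH1}. Our ladders are its type II chains, and our chains of soft lines correspond to its irregular chains.

\section{Basic setup}
\subsection{Notation}
From now on time is measured in units of $L$, so that
\[i\partial_tu=\tfrac L2|D|^2u+L^{1/2}|u|^2u,\qquad 0<t\le\tau,\qquad D=-i\nabla .\]
For two times $t,t'$ we put $\tm=L(t-t')$. With $\epsilon>0$ a small absolute constant, set
\[\theta=L^{-1/1000},\quad q_0=L^{-1/2+\epsilon},\quad Q=L^{-1/2+2\epsilon},\quad Q_1=L^{-1/2+4\epsilon},\quad N=\lfloor\log L\rfloor^2.\]
Constants may depend on $f,\psi,\tau$ and on a large exponent $s$. We write $\lessapprox$ for inequalities up to powers of $\log L$. \emph{Negligible} means $O(L^{-A})$ for every $A$. The function $\chi$ is a smooth radial cutoff supported in the unit ball and equal to $1$ on half of it, and $P_{\ge q}=1-\chi(D/q)$.

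Choose real Schwartz functions $\chi_1,\chi_2$ on $\Rb^3$, with $\chi_1$ and $\widehat{\chi_2}$ compactly supported and $\sum_{n\in\Zb^3}\chi_i(\cdot-n)^2=1$. For a \emph{label} $m=(m_y,m_k)\in\Zb^6$ let
\[\Pi_m(t)=\chi_1(D-m_k)\,\chi_2(Y_t-m_y),\qquad Y_t=x/L-tD .\]
Then $\sum_m\Pi_m\Pi_m^*=1$ and $\|\Pi_m\|_{HS}\lesssim L^{3/2}$. The space $\Hc^s$ has norm
\[\|\jb{x/L}^su\|_2+\|\jb D^su\|_2\sim\Big(\sum_m\jb m^{2s}\|\Pi_m^*u\|_2^2\Big)^{1/2}.\]
For nonnegative numbers $c_{m,m'}$ and for an operator $A$, put
\[[c]_\sigma=\sum_n\jb n^s\sup_m\jb m^\sigma c_{m+n,m},\qquad|A|_\sigma=\big[\,\|\Pi_m^*A\Pi_{m'}\|\,\big]_\sigma .\]
An operator has \emph{transfer} at most $q$ if its kernel in frequency space is supported in $|k-k'|\le q$. If its $j$-fold commutators with $D$ are $O(q^j)$ for all $j$, then averaging over translations gives it transfer at most $L^\epsilon q/2$ at a negligible cost.

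\subsection{Kinetic profiles}
The right side of \eqref{wke} equals $\Gc[f]-2\,\mathrm{Re}\,\Dc[f]\,f$, where
\begin{align*}
\Gc[f]&=2\int_\Rb\!\int e^{i\tm a\cdot b}f_1f_2f_3\,da\,db\,d\tm,\\
\Dc[f]&=2\int_0^\infty\!\!\int e^{i\tm a\cdot b}(f_2f_3-f_1f_3+f_1f_2)\,da\,db\,d\tm .
\end{align*}
By stationary phase the inner integrals are $O(\jb\tm^{-3})$. So $\Gc[f]$ is Schwartz, while $\Dc[f]$ and its derivatives are bounded in $k$ and decay rapidly in $y$.

In Section \ref{local} we define two further polynomial maps $\Gc'[f]$ and $\Dc'[f]$, the next order corrections. They are $O(L^{-3/10})$ in the same two classes of symbols, and $\Gc'[f]$ is real for real $f$. Consider, with initial value $f_\ini$, the equations
\begin{align}
(\partial_t+k\cdot\nabla_y+2\,\mathrm{Re}\,\Dc[f])f^\zeta&=\zeta\,\Gc[f^\zeta],\label{fz}\\
(\partial_t+k\cdot\nabla_y+2\,\mathrm{Re}\,\Dc^1)g^z&=z^2\Gc[g^z]+z^3\Gc'[f^{z^2}]+2\alpha\nabla_y\Big(\int f\,dk\Big)\cdot\nabla_kf^{z^2},\label{gz}
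\end{align}
where
\[\Dc^z=z^2\Dc[g^z]+z^3\Dc'[f^{z^2}],\qquad w^z=\int g^z\,dk .\]

\begin{lem}\label{profiles}
There is $\eta>0$ such that, for $|z|\le1+\eta$ and $|\zeta|\le(1+\eta)^2$, these equations have solutions on $[0,\tau]$ that are analytic in the parameter and bounded in $C^1_t\mathcal S$. Moreover $f^1=f$, the function $g^1$ is real, and $g^z-f^{z^2}=O(L^{-3/10})$ in $C^1_t\mathcal S$.
\end{lem}
\begin{proof}
The integral of $\jb{k_i}^{-10}\jb{k_j}^{-10}$ against $\delta(a\cdot b)$ is bounded uniformly in $k$, for any two of $k_1=k+a$, $k_2=k+a+b$, $k_3=k+b$. Also $\max|k_i|\ge|k|/3$. Hence $\Gc$ and the loss term obey tame estimates in $L^\infty$ with weight $\jb{y,k}^s$, $s\ge10$. They commute with translations in $y$ and $k$. So solutions persist, and remain Schwartz, while the norm with $s=10$ is bounded.

Since $\Gc$ is positive, $f\ge0$, and for $|\zeta|\le1$ the Picard iterates of \eqref{fz} are bounded pointwise by $f$. Gronwall's inequality extends the solution to a larger disc. For $z=1$, \eqref{gz} is an $O(L^{-3/10})$ perturbation of \eqref{wke}. Solving it determines $\Dc^1$. For general $z$ it is then such a perturbation of \eqref{fz}.
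\end{proof}

\subsection{The expansion and the key estimates}
Let $w=w^1(t,x/L)$. Let $S(t,t')$ be the unitary propagator of $\frac L2|D|^2+2L^{1/2}w$, and put $S(t)=S(t,0)$. Let $U(t,t')$ be the propagator obtained by adding the damping $-\Op(\Dc^1)$ to its generator, and let $R=\mathbf 1_{t>t'}U(t,t')$. Define the formal series $u(z)=\sum z^nu_n$ by
\begin{equation}\label{series}
u=R\big[\delta_{t=0}u_\ini+F_z(u)\big],\qquad F_z(u)=-izL^{1/2}(|u|^2-2w^z)u+\Op(\Dc^z)u ,
\end{equation}
where conjugation acts on coefficients. At $z=1$ this is \eqref{nls}.

In \eqref{series} we replace $R$, $\Op(\psi)$, $\Op(\Dc^z)$ and $w^z$ by versions of transfer at most $q_0/2$. This is a negligible change, since their $j$-fold commutators with $D$ are $O(L^{-j/2})$.

Let $J(t,t')=\sum z^nJ_n$ be the real-linear response, defined by
\begin{equation}\label{resp}
J=R+R\,F_z'(u)\,J=R+J\,F'_z(u)\,R .
\end{equation}
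Finally put $u_\app=\sum_{n\le N}u_n$.

\begin{prop}\label{key}
There is $\rho<1$ such that, for every $s$ and every Schwartz $\varphi$, uniformly in $t,t'$ and $n\le N$,
\begin{gather}
\Eb\|u_n(t)\|_{\Hc^s}^4+\Eb\|J_n(t,t')\|^2_{\Hc^{s+10}\to\Hc^s}\lesssim L^{20}\rho^n,\label{key1}\\
\big\|\Eb[u_\app\otimes\overline{u_\app}]-\Op(f)\big\|+\mathrm{Var}\big(L^{-3}\langle u_\app,\Op(\varphi)u_\app\rangle\big)\lesssim\theta^{1/4}.\label{key2}
\end{gather}
\end{prop}

\section{Structure of the expansion}
\subsection{Graphs}
We use up to four \emph{replicas} $u(z_i)$, driven by the same noise. Iterating \eqref{series} and applying Wick's theorem writes their moments as sums over graphs.

A \emph{vertex} carries a time, a replica index and a factor $\mp iz_iL^{1/2}$. It has three child slots (type $c$) and one parent slot (type $p$). Two slots have positive charge and two have negative charge. A pair of slots is \emph{neutral} if the charges are opposite, and \emph{like} otherwise.

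An edge carries a \emph{kernel} $M(t,t')$. This is a matrix of operators on $L^2(\Rb^3)$, indexed by the replicas and the types of the slots at its ends. The bare kernel $M_0$ is diagonal in the replicas, with
\[M_0^{cp}=R,\qquad M_0^{pc}(t,t')=R(t',t)^*,\qquad M_0^{cc}=M_0^{pp}=0 .\]
A mixed component is \emph{causal} if it vanishes unless the child slot is at the strictly later time.

Vertices with two slots are called \emph{sources}. The initial covariance is a $pp$ source. The term $\Op(\Dc^z)$ gives $pc$ and $cp$ sources, and so does a potential. A quadratic observable is a $cc$ source.

The covariance $\Eb[u\otimes\bar u]$ is the sum of all connected graphs with two legs. Its covariance with an observable is the same sum with that source inserted once. Graphs in which the arrows from a vertex to its parent contain a cycle may be included, since they vanish. The combinatorial coefficient of a graph with $n$ vertices is $O(C^n)$.

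\subsection{Lines and blobs}\label{lines}
The slots of a vertex can be grouped into two neutral pairs in two ways. Let $q',q''$ be the corresponding total momenta, and split the vertex according to
\[1=\big[1-\chi(q'/q_0)-\chi(q''/q_0)\big]+\chi(q'/q_0)+\chi(q''/q_0).\]
The first term is the \emph{hard} vertex. The other two are \emph{soft}.

We open each soft vertex into a \emph{line}, which joins its two neutral pairs. The pair of child slots observes the density. The other pair feels it as a potential. We direct the line from the first end to the second.

After this operation a hard vertex may be a cut vertex of its component, with legs joined. It then separates two neutral pairs, with momentum $q'$ say. We open its part $1-\chi(q'/q_0)$ into a line as well, and keep the part $-\chi(q''/q_0)$ as a vertex. In a graph of order at most $4N$ all transfers add up to less than $Q/2$, so we may insert $\chi(q'/Q)$. Thus \emph{every line has momentum at most $Q$}.

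The components left after opening all lines are called \emph{blobs}. The graph is recovered from the \emph{outer graph} formed by its blobs and lines. The only constraint is that the lines coming from hard vertices form a forest. The term $2w^z$ in \eqref{series} simply subtracts $w^z$ from the density of each blob that has no attachment other than one line end.

Group blobs according to their cuts by two edges. The sum $M$ of all blobs with two legs, in the presence of external sources $\Sigma_{\rm ext}$, then satisfies the Dyson equation
\begin{equation}\label{dyson}
M=M_0+M_0\big(\Sigma_\ini+\Sigma_{\rm ct}+\Sigma_{\rm ext}+\Sigma_1(M)+\Sigma_2(M)+\Sigma_{\ge3}(M)\big)M .
\end{equation}
Here $\Sigma_\ini$ is the initial covariance and $\Sigma_{\rm ct}$ comes from $\Op(\Dc^z)$. The term $\Sigma_1$ is one vertex with a loop, carrying only $-\chi(q''/q_0)$. The remaining terms are sums over \emph{skeletons} with edges $M$. These are graphs of hard vertices, with legs at two different vertices, that become $4$-edge-connected when the legs are joined.

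The term $\Sigma_2$ is the \emph{melon}, two vertices joined by three edges. In $\Sigma_{\ge3}$ we keep the skeletons with $3\le n\le4N$ vertices. They have no triple edges. The truncation does not affect Taylor coefficients of order at most $4N$ in $z$.

\subsection{Norms}
An \emph{atom} is a function
\[\phi(t)\,\phi'(t')\,\vartheta(t-t')\,S(t)AS(t')^*,\]
where $|\phi|,|\phi'|\le1$, $\vartheta$ is the indicator of an interval, $\|A\|\le1$ and $\|A\|_{HS}\le L^{3/2}$. Let $\|\cdot\|_{\rm at}$ be the infimum of the mass of a representation as an integral of atoms. For a component of a kernel, let $[M^{ab}]_\sigma$ be the norm $[\cdot]_\sigma$ of the numbers $\|\Pi_m(t)^*M^{ab}\Pi_{m'}(t')\|_{\rm at}$. Put
\[\|M\|=[M^{cc}]_s+[M^{pp}]_0+\sum_{ab=cp,pc}\inf\big\{[M_1]_0+[M_2]_s:M^{ab}=M_1+M_2,\ M_1\text{ causal}\big\}.\]
Parts measured by $[\cdot]_s$ are called \emph{decaying}. By Bernstein's inequality $\|M\|$ controls the density $M^{cc}(t,x;t,x)$ uniformly.

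Let $\|\Sigma\|_*$ be the norm of the bilinear map $(M,M')\mapsto M\Sigma M'$. At fixed inner times a product of two atoms is again an atom. So $\|\Sigma\|_*$ is bounded by the norm built like $\|M\|$, with $c$ and $p$ exchanged and with $\|\cdot\|_{\rm at}$ replaced by the time integral of the operator norm. In particular
\begin{equation}\label{fock}
\|\Sigma_1(M)\|_*\lesssim L^{1/2}q_0^3\|M\| .
\end{equation}

To estimate a graph we insert $\sum\Pi_m\Pi_m^*=1$ at every slot. The \emph{mismatch} $n_v$ of a vertex is the signed sum of its four labels.

\begin{lem}\label{labels}
Let $\Gamma$ be a skeleton with $n\le4N$ vertices. Suppose that, for fixed labels, normalized edges and all $|\phi|,|\phi'|\le1$,
\[\Big\|\iint\phi(t)\phi'(t')S(t)^*\Sigma_\Gamma(t,t')S(t')\,dt\,dt'\Big\|\le B\prod_v\jb{n_v}^{-2s}.\]
Then $\|\Sigma_\Gamma\|_*\lessapprox C^n(B+e^{-N^2})\prod_e\|M_e\|$.
\end{lem}
\begin{proof}
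Expand the functions $\vartheta$ of the two outer atoms in Fourier series. Frequencies below $e^{N^3}$ have total mass $O(N^3)$ and produce atoms. The rest has $\ell^2$ norm $O(e^{-N^3/2})$. At fixed times the graph is crudely $O(L^{Cn})$, so Plancherel's theorem with Hilbert--Schmidt values bounds this part by $e^{-N^2}$.

To sum over labels, split each mixed edge into its causal and decaying parts. Terms with a directed cycle of causal edges vanish. In the other terms, proceed upwards along the causal edges. The label at each parent slot is then determined by the labels of the decaying edges, the label of a child leg, the mismatches, and the jumps of the label along edges. All but the leg label are summed with weight $\jb\cdot^{-s}$, at a cost $C^n$.

Either a causal path joins a child leg to a given parent leg, and the term is causal, or the label of that parent leg is a signed sum of the summed variables. In the second case the term is decaying.
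\end{proof}

The factors $\jb{n_v}^{-2s}$ come for free. The frequency part of $n_v$ is bounded, and $Y_t$ obeys the Leibniz rule on $u_1\bar u_2u_3$. So a vertex is $\jb{n_v}^{-A}$ times a bounded combination of vertices of the same form, with other Schwartz cutoffs in place of $\chi_2$ and derivatives of $\chi_1,\chi$. The basic bounds of Lemmas \ref{vertices}(1),(2) and \ref{ladder} hold for these as well. Any other bound can be combined with them by a geometric mean, which changes its exponent as little as we like. We omit these factors from now on.

\section{Dispersive estimates and vertices}
\subsection{Regular kernels}
A complex potential $\Phi(t,x)$ is \emph{admissible} if $\Phi=\Phi_1+\Phi_2$, where both terms have frequencies at most $Q$ and
\[\|\Phi_1\|_{L^\infty}\le\theta,\qquad\|\Phi_2\|_{L^1_tL^\infty_x}\le\theta^2 .\]
Let $U_\Phi$ be $U$ with this potential added. Given symbols $g=(g_{ij})$ bounded in $C^1_t\mathcal S$, the associated \emph{regular kernel} is
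\begin{gather*}
M^{cp}=\mathbf 1_{t>t'}U_\Phi(t,t'),\qquad M^{pc}=\mathbf 1_{t<t'}U_{\bar\Phi}(t',t)^*,\qquad M^{pp}=0,\\
M^{cc}=\mathbf 1_{t\ge t'}U_\Phi(t,t')\Op(g(t'))+\mathbf 1_{t<t'}\Op(g(t))U_{\bar\Phi}(t',t)^* .
\end{gather*}
We write $G\circ G'$ for the pointwise product of integral kernels.

\begin{lem}\label{regular}
Let $M$ be regular.

(1) We have $\|M\|\lesssim1$ for every $s$. Up to a negligible error, the atoms can be chosen with $\phi,\phi'$ indicators of intervals and with $A$ of transfer at most $L^\epsilon Q$.

(2) Let $G,G_i$ be blocks of $M$, multiplied by the cutoffs at their ends and divided by weights that are summable as in $\|M\|$. We also allow the operators $\Pi_m(t)S(t,t')\Pi_m(t')^*$, and adjoints. Then
\begin{gather}
|G(t,x;t',x')|\lesssim\jb\tm^{-3/2}\big\langle(x-x'-\tm m_k)/\jb\tm\big\rangle^{-1000},\label{point}\\
\|G_1\circ G_2\|\lesssim\jb\tm^{-3/2},\qquad\|G_1\circ\overline{G_2}\circ G_3\|\lesssim\jb\tm^{-3},\label{prod}\\
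\|P_{\ge q}(G_1\circ\overline{G_2})\|\lesssim\min(1,q^{-4}\jb\tm^{-2}).\label{bubble}
\end{gather}
The bounds \eqref{prod} persist if each $G_i$ is translated in either variable.
\end{lem}
\begin{proof}
The operators $D$ and $Y_t$ are conserved by the free flow. By Duhamel's formula, their iterated commutators with $U_\Phi$ are bounded in terms of the time integrals of their commutators with $2L^{1/2}w+\Phi-i\Op(\Dc^1)$. For $D/Q$ and $Y_t$ these integrals are bounded at every order. This gives the decay of blocks away from the diagonal, and the bound on the transfer.

The operators $S(t)^*U_\Phi(t,0)$, $S^*\Pi_mS$ and $S^*\Op(g)S$ have bounded variation in $t$. Hence they are integrals of indicators times fixed operators, and (1) follows.

For (2) use instead $\jb\tm^{1/2}D$ and $\jb\tm^{-1/2}(x-L(r-t')D)$, where $r$ is the running time. A $j$-fold commutator with the potentials is bounded by
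\[L^{1/2}(\jb\tm^{1/2}/L)^j+\|\Phi(r)\|_\infty(\jb\tm^{1/2}Q)^j .\]
Its integral is bounded for $1\le j\le j_0$, where $j_0$ is any absolute constant, once $\epsilon$ is small. Commutators with $\Op(\Dc^1)$, $\Op(g)$ and $\Pi_m$ are also bounded.

By Beals' theorem \cite[Ch.~8]{Zw}, $e^{i\tm|D|^2/2}G$ is pseudodifferential, and its symbol has many bounded derivatives in $\jb\tm^{1/2}k$ and $\jb\tm^{-1/2}x'$. The symbol is supported in $|k-m_k|\lesssim1$. For $|\tm|\le1$ all claims follow by integration by parts and Schur's test. For $|\tm|\ge1$ we obtain
\[G=|\tm|^{-3/2}e^{i|x-x'|^2/2\tm}\,b\big(|\tm|^{-1/2}x,|\tm|^{-1/2}x'\big),\]
where $b$ has many bounded derivatives, all decaying as in \eqref{point}. The products in \eqref{prod} have a nondegenerate quadratic phase, so the Calder\'on--Vaillancourt theorem \cite[Ch.~4]{Zw} applies. Translations only add linear phases. In \eqref{bubble} the phase cancels, and we integrate by parts four times and use Schur's test.
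\end{proof}

\subsection{Pairs}
Let $\Psi\in L^2(\Rb^6)$ be a unit vector. Apply $\Pi_m(t)S(t)$, or its conjugate, in each variable, with independent times and labels. We obtain a function $\Psi(\vx,\vx')$ of two space-time points. The pair is like or neutral according to the conjugations.

For $Q_1\le q\le1$, the pair has \emph{gap $q$} if it is like, or if it is neutral and its total momentum is at least $q$. By convention every pair has gap $1/L$.

\begin{lem}\label{pairs}
For all $t_0,r$, the function $\Psi_0(t,x)=\Psi(t,x;t+t_0,x+r)$ satisfies $\|\Psi_0\|_{L^2}\lesssim1$. If the pair is like, $\|\Psi_0\|_{L^2}\lesssim L^{-1/2}$. If it is neutral and $L^{-1/2}\le q\le1$, then
\[\|P_{\ge q}\Psi_0\|_{L^2}\lesssim(Lq)^{-1/2}.\]
If the pair has gap $q$, and $G$ is any translate of a kernel satisfying \eqref{point}, then
\begin{equation}\label{Q}
\Qc(\Psi):=L\iint|G(\vx,\vx')|^2|\Psi(\vx,\vx')|^2\,d\vx\,d\vx'\lesssim(Lq)^{-2/3}.
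\end{equation}
\end{lem}
\begin{proof}
The first bound is Bernstein's inequality. The second follows from $TT^*$ and \eqref{prod}.

For a neutral pair we use a virial identity, as in \cite{PV}. In the variables $X=(x+x')/2$ and $\varrho=x-x'$ the Hamiltonian is $L\,D_X\cdot D_\varrho$ plus a potential, and $D_X$ is the total momentum. Localize smoothly to a cone on which $D_X\cdot e\gtrsim q$, with $e$ a unit vector. The commutator of this cutoff with the potential is $O(L^{-1/2}/q)=O(1)$. The function $\arctan((\varrho-r')\cdot e)$ commutes with the potential and with $D_X$. Differentiating its expectation gives, for the localized function $\Psi_e$ and any $r'$,
\[Lq\int\big\|\jb{(\varrho-r')\cdot e}^{-1}\Psi_e(t)\big\|_2^2\,dt\lesssim1 .\]
The cutoffs $\Pi_m$ preserve this weight and commute with the localization up to $O((Lq)^{-1})$. Bernstein's inequality in $\varrho$ gives the claim.

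In \eqref{Q}, the region $|\tm|\ge T$ contributes $O(\jb T^{-2})$ by \eqref{point}. This settles the case $q=1/L$. Otherwise, the majorant in \eqref{point} is bounded in $L^2(\Rb^3)$, so the region $|\tm|\le T$ contributes $O(T/(Lq))$. Take $T=(Lq)^{1/3}$.
\end{proof}

\subsection{Networks}
Fix the labels of a graph. Expand its edges in atoms, and the functions $\vartheta$ in Fourier series truncated at $e^{N^3}$. This costs a power of $\log L$ per edge, and an error $O(e^{-N^2})$. The time integrals now factor. An edge becomes an operator $A$. A vertex becomes the tensor
\[(g_1,\dots,g_4)\mapsto L^{1/2}\iint\phi(t)\prod_i\big(\Pi_{m_i}(t)S(t)g_i\big)^\pm\,dx\,dt ,\]
with its hard symbol inserted, where $\pm$ indicates conjugation. A \emph{plain} vertex has symbol $1$.

Order the vertices and orient the edges accordingly. The graph is then a composition of operators on tensor powers of $L^2$, and it is bounded by the product of their norms. This orientation is unrelated to the arrows of time.

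A vertex with one, two or three incoming slots is a \emph{split}, a \emph{scattering} or a \emph{merge}. A \emph{rung} is a split followed at once by a merge, joined by two edges. It has two inputs and two outputs, and either of its vertices can be taken as the split. Scatterings and rungs are called \emph{gates}.

\begin{lem}\label{vertices}
(1) A split has norm $O(1)$. It has norm $O(q)$ if a smooth cutoff restricts one output, or the momentum of a neutral pair of outputs, to a ball of radius $q$. In particular a soft split has norm $O(q_0)$. The same holds for merges.

(2) A hard scattering has norm $O(L^{-\epsilon})$. If its inputs or its outputs have gap $q$, the norm is $O(L^{-1/2}/q)$.

(3) A rung with regular inner edges, whose inputs and outputs have gaps $q$ and $q'$, has norm $O((Lq)^{-1/3}(Lq')^{-1/3})$. If one inner edge is an arbitrary atom and the inputs have gap $L^{-1/10}$, the norm is $\lessapprox L^{-1/10}$.
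\end{lem}
\begin{proof}
(1) By $TT^*$, the square of the norm is at most $L\iint\|G_1\circ\overline{G_2}\circ G_3\|\,dt\,dt'$. The cutoffs, and the hard symbol, are averages of translations. So the integrand is $O(\jb\tm^{-3})$ by \eqref{prod}. With a cutoff it is also $O(q^3)$, by Bernstein's inequality. Finally $\int\min(q^3,\jb\tm^{-3})\,d\tm\lesssim q^2$.

(2) A term $\chi(q''/q_0)$ that pairs inputs with outputs is an integral of operators $e^{iq\cdot x}\otimes e^{-iq\cdot x}$, so it is $O(L^{1/2}q_0^3)$. The rest is $L^{1/2}$ times the $L^2$ pairing of two functions $\Psi_0$, with $P_{\ge q_0}$ inserted if the pair is neutral. Apply Lemma \ref{pairs} to both.

(3) With inputs $\Psi$ and outputs tested against $\Psi'$, the rung is $L\iint G_1G_2\Psi\Psi'$, averaged over translations of the arguments. By Cauchy--Schwarz it is at most $\Qc(\Psi)^{1/2}\Qc(\Psi')^{1/2}$.

Now let $G_2$ be an atom. By (1) we may assume that both vertices are plain. At a cost $L^{-1/10}$ we may also assume that $G_2$ and the output at the split have gap $L^{-1/10}$. For a fixed position of the merge, apply Lemma \ref{pairs} to this pair. It gives $\|G_2\Psi'\|_{L^2}\lesssim L^{-9/20}$. So the rung is at most $L^{1/20}\Qc(\Psi)^{1/2}\lesssim L^{-1/4}$.
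\end{proof}

We often use part (1) in the following way, which we call \emph{pinning}. Suppose two inputs of a gate form a neutral pair, cut off smoothly to momentum at most $q$, where $q\ge Q_1$. Suppose the one created later is a regular edge coming from a split. By Lemma \ref{regular}(1), the cutoff can be moved back to that split, after doubling $q$, with a negligible error. If the other input comes from the same split, we have restricted a neutral pair. If not, we fix its momentum, and we have restricted one output to a ball. In both cases we gain a factor $q$.

The same is true if the later input comes from a rung that does not create the other input. Outputs are pinned at merges in the same way.

A \emph{ladder} is a sequence of rungs, each fed by the two outputs of the previous one.

\begin{lem}\label{ladder}
Consider a ladder with $\ell$ rungs and regular inner edges, with fixed labels. At fixed times it acts on an operator placed between its two inputs. The time integral of its norm, on Hilbert--Schmidt operators or on bounded operators, is at most $C^\ell/\ell!$.
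\end{lem}
\begin{proof}
Edges between rungs are bounded. Up to translations, a rung maps $X$ to $L\,G_1\circ G_2\circ X$. By \eqref{point} its norm is $O(L\jb\tm^{-3})$ on Hilbert--Schmidt operators. On bounded operators we use Schur's test. The rows and columns of $G_2$ and of $X$ are bounded in $L^2$, the latter by frequency localization. So
\begin{equation}\label{schur}
\|G_1\circ G_2\circ X\|\lesssim\jb\tm^{-3/2}\|X\| .
\end{equation}

Let $T_i$ be the later of the two times of rung $i$. The parent slot of that vertex lies on a causal edge. Hence $T_i<\max(T_{i-1},T_{i+1})$ for $1<i<\ell$, and the sequence $T_i$ first decreases and then increases. Such sequences have volume at most $(2\tau)^\ell/\ell!$. Given $T_i$, the integral of $L\jb\tm^{-3/2}$ over the other time is bounded.
\end{proof}

\section{Skeletons: a rigidity theorem}\label{skel}
By Lemma \ref{vertices}(1), $\Sigma_2$ is a trilinear map of norm $\lessapprox1$. We now treat the larger skeletons.

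The only one with three vertices is the \emph{triangle}. Its middle vertex is doubly bonded to each of the others. Put $q_1=L^{-1/200}$ and $T_0=L^{1/10}$. Let $\Sigma_\triangle$ be the \emph{local triangle}. It has plain vertices, both double bonds are restricted to $|\tm|\le T_0$, and $P_{\ge q_1}$ is inserted at the middle vertex if these bonds are neutral.

\begin{prop}\label{rigid}
Let $M$ be regular.

(1) If $\|X\|\le L^{-\epsilon}$, then $\|\Sigma_{\ge3}(M+X)\|_*\le1$.

(2) The derivative of $\Sigma_{\ge3}$ at $M$ has norm $O(L^{-1/20})$.

(3) We have $\|\Sigma_{\ge3}(M)-\Sigma_\triangle(M)\|_*\lesssim\theta^2L^{-1/2}$.
\end{prop}

\subsection{The algorithm}
A \emph{piece} is a connected induced subgraph $H$ of the skeleton, with at least two vertices and no bridge, together with a distinguished \emph{exit leg} at a vertex $e$. Its other legs are incoming. The skeleton is a piece with two legs. Every other piece has at least four legs, and no vertex carries more than two.

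A \emph{step} selects a vertex $v\ne e$ of $H$. We take one with two legs if possible. Otherwise we take one with a single leg that is not doubly bonded to $e$. This is possible, since there are at least two candidates. In the initial step we take the vertex of the incoming leg.

Since $v$ has degree at most $3$ in $H$ and $H$ has no bridge, $H-v$ is connected. Delete the bridges of $H-v$. The components are single vertices or pieces, and we call the latter the \emph{children} of $H$. The components form a tree $\Tc$, and every leaf of $\Tc$ is adjacent to $v$. Root $\Tc$ at the component of $e$, and let the bridge towards the root be the exit leg of each other component.

We place $v$ first, and then the components from the leaves to the root, ordering each child recursively. Then $v$ is a scattering or a split, and the single vertices are merges.

Suppose $v$ is a split. Every vertex other than $e$ then has degree at least $3$ in $H$. So a single vertex other than $e$ with at most two neighbours in $\Tc$ is adjacent to $v$. There are therefore at most five single vertices. A single leaf other than $e$ is doubly bonded to $v$. We call it the \emph{partner} of $v$ and place it right after $v$, so that the two form a rung.

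Counting the three edges of $v$ classifies the non-initial split steps.
\begin{itemize}
\item \emph{Final step}: no child. Then $H$ consists of $v$, its partner and $e$, and both outputs of the rung enter the merge $e$.
\item \emph{Branching step}: at least two children.
\item \emph{Simple step}: one child, and $\Tc$ has no other node.
\item \emph{Rung step}: one child, which contains $e$, and a partner. There is no other node.
\item \emph{Exit step}: one child, and $e$ is a single vertex. Then $\Tc$ is a path of one of the forms
\[e\text{--child},\qquad e\text{--}e'\text{--child},\qquad e\text{--child--partner},\qquad\text{partner--}e\text{--child},\]
with $e'$ a single vertex. In each case $e$ has degree $2$ in $H$. In the first three forms $e$ is adjacent to $v$. In the last it is adjacent to the partner.
\end{itemize}
The initial step has a child. Hence every piece contains a gate. It follows that \emph{all vertices before the first gate are splits, and all vertices after the last gate are merges}.

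\subsection{Proof of Proposition \ref{rigid}(1)}
Write each edge as $M$ or $X$. Let $r_0$ be the number of edges $X$. Let $r_1,r_2,r_3$ be the numbers of scatterings, final steps and exit steps.

\emph{Counting vertices.} The tree of steps has at most $r_1+r_2$ leaves. So there are $O(r_1+r_2)$ branching steps, and $O(r_1+r_2)$ children of branching steps.

Consider a scattering step. Each single vertex other than $e$ has degree $2$ in $H$. It acquired this degree when some piece was created, and that piece also had a scattering step. A new piece has at most three new legs, because each branch of $\Tc$ contains a neighbour of $v$. So scattering steps create $O(r_1)$ merges in total.

Splits and merges are equal in number, and a rung step has one of each. Hence there are $O(r_1+r_2+r_3)$ vertices outside the rung steps.

Group the rungs of the rung steps into maximal ladders, and place each ladder consecutively at the position of its first rung. Consider the later input of that rung. Either it comes from a vertex outside the rung steps, or it comes from a rung that does not create the other input. Let $r_4$ count the second case, and let $r=r_0+\dots+r_4\ge1$. There are $O(r)$ ladders.

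We call a vertex \emph{explicit} unless it lies in an interior rung of a ladder and that rung touches no edge $X$. There are $O(r)$ explicit vertices. The others form $O(r)$ regular ladders, to which we apply Lemma \ref{ladder}. The factorials absorb the constant $C^n$ of Lemma \ref{labels} and the sums over slot types. There are at most $(CN)^{Cr}$ configurations with a given $r$. So it suffices to gain $L^{-cr}$, with $c=c(\epsilon)>0$.

\emph{Gains.} Each edge $X$ and each scattering gains $L^{-\epsilon}$.

Next consider a final step, or a rung counted by $r_4$, with no edge $X$ nearby. Take the outputs of the rung in the first case and its inputs in the second. Either they have gap $L^{-1/10}$, and Lemma \ref{vertices}(3) applies, or they can be pinned. Either way we gain $L^{-1/10}$. Each such site involves boundedly many vertices, so a fixed fraction of the sites are disjoint, and their gains multiply.

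It remains to gain from the exit steps. A \emph{segment} is a maximal sequence of consecutive simple, rung and exit steps. There are $O(r_1+r_2)$ segments. Those with fewer than $6/\epsilon$ exit steps are paid for by the gains above. In each of the other segments we change the order.

Regard the exit leg of its first piece as incoming. In each exit step, place $e$ first, so that it becomes a scattering. Place next its neighbour among $v$ and the partner, and then the remaining single vertex, if any. From the list above, each of these vertices has an incoming and an outgoing slot. The edge to the exit of the child now points towards the child, as the next exit step requires.

Two edges are left over. The initial exit edge is incoming at both ends, and the last one is outgoing at both ends. We bound them by their Hilbert--Schmidt norms, which costs $L^3$. An edge that receives both roles from two segments is simply traversed, and an external leg costs nothing. Rung steps and their relative order are unchanged.

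A segment with $j\ge6/\epsilon$ exit steps thus gains $L^{3-\epsilon j}\le L^{-\epsilon j/2}$. This proves the bound $L^{-cr}$, and hence (1).\qed

\subsection{Proof of Proposition \ref{rigid}(2) and (3)}
By the bound just proved, we may assume that $r$ is at most a constant. Logarithmic losses are then harmless. We use the original order. The following observation drives the proof.

\emph{The inputs of the first gate yield a factor $L^{-1/3}$, and so do the outputs of the last gate.} For a like pair this is Lemma \ref{vertices}. For a neutral pair, decompose its momentum dyadically into scales $q$, with lowest scale $Q_1$. Pinning gains $q$. Above the lowest scale, the gate gains $L^{-1/2}/q$ or $(Lq)^{-1/3}$.

For (2), one edge is arbitrary. If it is neither an input nor an inner edge of the first gate, we use the observation there. If it is an input, we use the last gate. If it is an inner edge, we either pin the inputs at scale $L^{-1/10}$ or use the second part of Lemma \ref{vertices}(3). This proves (2).

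For (3), all edges are regular. If there are two gates, or if the only gate is a rung, the two factors multiply to $L^{-2/3}$. So suppose the only gate is a scattering $v_0$.

If its inputs are neutral with momentum $q\le q_1$, then so are its outputs. Pinning on both sides gives
\[q^2\cdot Q_1/q\le q_1Q_1\ll\theta^2L^{-1/2}.\]
So we may insert $P_{\ge q_1}$ at $v_0$, which then has norm $O(L^{-1/2}/q_1)$. It is now enough to gain a further $L^{-1/50}$. In particular we may replace all vertices by plain ones. Put $\delta=L^{-1/10}$.

\emph{Case 1: the inputs of $v_0$ come from different splits.} Let $v$ be the later one, and move $v_0$ to just after it. Together they have two inputs $\Psi$ and four outputs $\Psi'$. By pinning and Lemma \ref{vertices}(1), we may assume that the two inputs have gap $\delta$, and that so do the two outputs at $v$. Let $G$ be the edge from $v$ to $v_0$. Apply Lemma \ref{pairs} to the outputs at each of the two vertices. We get
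\[L\|G\Psi\|_{L^2}\|\Psi'\|_{L^2}\lesssim L^{1/2}(L\delta)^{-1/3}(L\delta)^{-1/2}(Lq_1)^{-1/2}\le L^{-7/10}.\]
The case in which the outputs of $v_0$ enter different merges is symmetric.

\emph{Case 2: $v_0$ is doubly bonded to a split $v$ and to a merge $v'$.} Regard the double bonds as operators $B_1,B_2$ on $L^2_{t,x}$. The three vertices contribute at most $L^{3/2}\|B_1\|\|B_2\|$. By \eqref{prod} and \eqref{bubble}, using the cutoff at $v_0$, we have $\|B_i\|\lesssim L^{-1}q_1^{-2}$. The part of $B_i$ with $|\tm|\ge T_0$ has norm
\[\lesssim L^{-1}\big(T_0^{-1/2}+q_1^{-4}T_0^{-1}\big).\]
These parts contribute $O(L^{-1/2-1/25})$, so we may restrict both bonds to $|\tm|\le T_0$. If the skeleton is the triangle, we have arrived at $\Sigma_\triangle$.

Otherwise $\{v_0,v'\}$ is the last piece, and $v$ was selected in the step before. Its third edge does not end at $v'$, by $4$-edge-connectivity. So it ends at the exit of that step, which comes after $v'$. Hence $v,v_0,v'$ together form an operator with two inputs and two outputs.

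By pinning, we may assume that these inputs have gap $\delta$. By \eqref{point}, the kernel $L^{3/2}B_2B_1$ has a translation invariant majorant of integral $O(L^{-1/2}T_0^2)$. Lemma \ref{pairs} then gives the bound $L^{-1/2}T_0^2(L\delta)^{-1/2}=L^{-3/4}$.\qed

\section{Summing the blobs}\label{blobs}
\subsection{Local graphs}\label{local}
Freeze $(t,y)$, and evaluate the local triangle at $z=1$ on the translation invariant kernel
\[M^{cc}=f(t,y,D)e^{-i\tm|D|^2/2},\qquad M^{cp}=\mathbf 1_{\tm>0}\,e^{-i\tm|D|^2/2}.\]
Multiply its symbol by $e^{i\tm|k|^2/2}$ and integrate in $t'$. The $pp$ and $pc$ components of the result define $\Gc'[f]$ and $-\Dc'[f]$. The $cc$ component vanishes by causality.

The time integrals give a factor $\alpha T_0^2=L^{-3/10}$. The momentum integrals converge absolutely, because the edges $M^{cc}$ determine all loop momenta. After all momenta are shifted by $k$, the phases and the cutoff do not depend on $k$. So derivatives fall only on $f$, and the properties claimed before \eqref{fz} hold. Reality of $\Gc'$ follows from Hermitian symmetry.

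The same procedure applied to the plain melon gives $\Gc[f]$ and $-\Dc[f]$. Indeed, write $C$ for $M^{cc}$ and $R$ for $M^{cp}$. The $pp$ component of the melon is $2L\,C\circ\bar C\circ C$, and its $pc$ component is $-L(4R\circ\bar C\circ C-2\bar R\circ C\circ C)$.

\begin{lem}\label{markov}
Let $M$ be regular, with symbols $g_{ij}$. Let $\Sigma_{\rm kin}$ be the source, local in time, with $pp$ component $z_iz_j\Op(\Gc[g_{ij}])$, with $pc$ component $-z_i^2\Op(\Dc[g_{ii}])$, and with the corresponding $cp$ component. Then
\[\|M(\Sigma_2(M)-\Sigma_{\rm kin})M\|\lesssim L^{-0.55}.\]
For one replica the same holds for $\Sigma_\triangle$, with $z^3\Gc'[g]$ and $z^3\Dc'[g]$.
\end{lem}
\begin{proof}
Suppose one vertex of the melon has a soft cutoff. By Lemma \ref{regular}(1) we can insert one of radius $Q_1$ at the other vertex, so this term is $\lessapprox Q_1^2$. We may therefore use plain vertices. By \eqref{prod} we may restrict to $|\tm|\le L^{0.3}$, with error $O(L^{-0.6})$.

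Labels of decaying edges may be assumed to be at most $L^{1/100}$. Edges with larger frequency then lie on one causal path between the legs. In both graphs the remaining edges connect all the vertices. Let $T$ be the largest $\jb\tm$ in the graph. By \eqref{point}, we may assume that $|\tm||m_k|\le L^{1/25}T$ on every edge.

On such a block, Duhamel's formula gives
\[U_\Phi(t,t')=e^{-2i\alpha\tm w}e^{-i\tm|D|^2/2}+O\Big(L^{1/25}T^2L^{-3/2}+T/L+\int_{t'}^t\|\Phi\|_\infty\Big).\]
The same holds for $S$. Within the same error we may evaluate $g$ and $w$ at the time of the left leg, and move the factors containing $w$ to that leg. By \eqref{schur}, these replacements change the melon by $O(L^{-0.8})$ in $\|\cdot\|_*$.

The pointwise product of kernels corresponds to convolution of their symbols in $k$. So the melon has become $L\,\Op(\sigma_\tm(t))S(t,t')$, where $\sigma_\tm=O(\jb\tm^{-3})$ is the integrand in $\tm$ of $z_iz_j\Gc$ or $-z_i^2\Dc$.

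The triangle has total weight $L^{-3/10}$. The same replacements, and the composition of its symbols, have relative error $O(L^{-1/2})$.

It remains to localize in time. The blocks of $S(t)^*\Op(\sigma_\tm(t))S(t)$ have bounded variation in $t$, uniformly in the label, because $\sigma_\tm$ decays in $y$. So we may treat this operator as an indicator times a fixed operator. Take atoms for the outer factors $M$ as in Lemma \ref{regular}(1).

Replacing $t'$ by $t$ in the right atom changes the integrand only when $t$ is within $|\tm|/L$ of a jump. A jump is either fixed, or at a fixed distance from the outer time. In both cases the difference is an integral of atoms of mass $O(|\tm|/L)$. Integrating in $\tm$ finishes the proof.
\end{proof}

\subsection{The Dyson equation}
\begin{prop}\label{blob}
Let $|z_i|\le1+\eta$.

(a) For $\|\Sigma_{\rm ext}\|_*\le\theta$ there is a kernel $M$, analytic in $(z,\Sigma_{\rm ext})$, whose Taylor coefficients of order at most $4N$ in $z$ are the sums of blobs. It satisfies
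\[\|M\|\lesssim1,\qquad|M^{cc}_{ij}(t,t)-\Op(f^{z_iz_j}(t))|_s\lessapprox\theta .\]

(b) For one replica, with $\Sigma_{\rm ext}$ given by an admissible potential $\Phi$, there is also such a kernel, and
\[\sup_{t,x}\big|M^{cc}(t,x;t,x)-w^z(t,x/L)\big|\lesssim\theta^{3/2}L^{-1/2}.\]
\end{prop}
Part (b) is the stability of the feedback loop. A potential of size $\theta$ changes the density by so little that, after multiplication by $L^{1/2}$, the result is much smaller than $\theta$.

\begin{proof}
\emph{Step 1: the reference kernel.} In case (a) put $\Phi=0$, $g_{ij}=f^{z_iz_j}$ and $\pi=z_iz_j\Gc[g_{ij}]$. In case (b) put $g=g^z$ and $\pi=z^2\Gc[g^z]+z^3\Gc'[f^{z^2}]$. Let $M'$ be the regular kernel associated with $\Phi$ and $g$. Let $M_*$ solve the linear Dyson equation whose sources are $\Sigma_\ini$, the potential $\Phi$, and the local $pp$ source $\Op(\pi)$.

Up to negligible errors, $\Ec=M_*-M'$ has only a $cc$ component. For $t\ge t'$ it equals $U_\Phi(t,t')\Ec(t')$, where $\Ec(t)=M_*^{cc}(t,t)-\Op(g(t))$, and symmetrically for $t<t'$. Put
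\[\Us_{t,r}A=U_\Phi(t,r)\,A\,U_{\bar\Phi}(t,r)^* .\]
Compare the equation of $M^{cc}_*(t,t)$ with \eqref{fz} or \eqref{gz}, using symbol calculus to first order. In case (a) we get $\|\Ec\|\lesssim L^{-3/10}$. In case (b) the last term of \eqref{gz} matches the commutator with $2L^{1/2}w$, and we get
\begin{equation}\label{err}
\Ec(t)=-i\int_0^t\Us_{t,r}\big[\Phi(r),\Op(g(r))\big]\,dr+O(L^{-3/5}).
\end{equation}
Here and below, errors at fixed time are measured in $|\cdot|_s$. In particular $\|\Ec\|\lesssim\theta Q$.

\emph{Step 2: phase mixing.} The last bound just fails to be enough, since $Q>L^{-1/2}$. We claim that in case (b)
\begin{equation}\label{mix}
\Ec(t)=\sum_{j=1}^3[x_j,A_j(t)]+O(\theta^2Q),\qquad|A_j|_s\lessapprox L^{-1}.
\end{equation}
The contributions to \eqref{err} of $\Phi_2$, and of the times $t-r\le L^{-1/4}$, are $O(\theta^2Q)$. For the rest, write
\[[\Phi_1,\Op(g)]=-\sum_j[D_j,B_j]+O(Q^2),\qquad B_j=\Phi_1\Op(\partial_{k_j}g).\]
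We have $|B_j|_s+|[x,B_j]|_s\lesssim\theta$ and $|[D,B_j]|_s\lesssim\theta Q$. Fix $r$ and $j$, and let $B(t)=\Us_{t,r}B_j$.

Commute the equation of $B(t)$ with $D$ and with $x-L(t-r)D$. For $D$, the source is bounded by
\[\alpha\,\big|[\nabla_yw,B]\big|_s+\theta Q\|\Phi\|_\infty+\theta/L .\]
For the second operator, it is bounded by $L(t-r)$ times this, plus $\theta$. A first pass gives $|[D,B]|_s\lesssim\theta Q$ and $|[x,B]|_s\lesssim\theta LQ$. Since $w$ is a smooth function of $x/L$, it follows that $|[\nabla_yw,B]|_s\lesssim\theta Q$. So the first source has integral $O(\theta^2Q)$, and
\[\Us_{t,r}[D_j,B_j]=[D_j,B(t)]+O(\theta^2Q)=\frac{[x_j,B(t)]+O(\theta)}{L(t-r)}+O(\theta^2Q).\]
Integrating in $r$ gives \eqref{mix}.

\emph{Step 3: the defect.} Let $Y(X)$ be the bracket in \eqref{dyson}, evaluated at $M_*+X$, minus the sources that define $M_*$. Let $E=Y(0)$, so that $\|E\|_*\lessapprox1$. We claim that
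\begin{equation}\label{defect}
\|M_*EM_*\|\lessapprox\varrho,\qquad\varrho=\theta\ \text{ in (a)},\quad\varrho=\theta^2Q\ \text{ in (b)}.
\end{equation}
First evaluate all graphs on $M'$. Combine \eqref{fock}, Proposition \ref{rigid}(3) and Lemma \ref{markov}. The local sources obtained cancel $\Sigma_{\rm ct}-\Op(\pi)$. The error is $O(L^{-3/10})$ in (a), and $O(\theta^2L^{-1/2})$ in (b). Replacing $M'$ by $M_*$ in the outer factors of this estimate costs $\lessapprox L^{-3/10}$ in (a). In (b) we return to this point below.

Next restore $\Ec$ inside the graphs. By Proposition \ref{rigid}(1) and Cauchy's estimate, terms of order at least two in $\Ec$ are $\lessapprox L^{2\epsilon}\|\Ec\|^2$. The linear term of $\Sigma_{\ge3}$ is $O(L^{-1/20}\|\Ec\|)$. This proves \eqref{defect} in (a).

In (b), consider the melon with one edge $\Ec$. By Lemma \ref{vertices}(1) and \eqref{schur}, we may take plain vertices and $|\tm|\le L^{0.3}$. Insert \eqref{mix}. The error term contributes $O(\theta^2Q)$. The commutator multiplies the kernel by $x-x'$, up to a term of size $\jb\tm|A_j|_s$. We put the factor $x-x'$ on another covariance edge, where it costs $\jb\tm$. By \eqref{schur} the result is
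\[\lessapprox L^{-1}\int_0^{L^{0.3}}\jb\tm^{-1/2}\,d\tm\lesssim L^{-0.8}.\]

Finally consider the outer factors in (b). Lemma \ref{markov} uses only that they are integrals of atoms built from indicators. By \eqref{err} this is also true of $M_*$. So the lemma holds with outer factors $M_*$, and \eqref{defect} follows.

\emph{Step 4: the fixed point.} With $M=M_*+X$, equation \eqref{dyson} reads $X=M_*Y(M_*+X)$. Iterating it once gives
\begin{equation}\label{fixed}
X=W+WY(X)(M_*+X),\qquad W=M_*Y(X)M_* .
\end{equation}
Let $\Ls X=M'(D\Sigma_2(M')X)M'$. Then $\Ls^\ell X$ is a ladder with $\ell$ rungs, closed by $X$ and placed between two factors $M'$. By Lemma \ref{ladder}, and the summation of labels in Lemma \ref{labels}, $\|\Ls^\ell\|\le C^\ell/\ell!$. So $1-\Ls$ has a bounded inverse.

Write \eqref{fixed} as $X=\Ls X+\mathscr F(X)$. In $WYM_*$, each factor $E$ stands between two factors $M_*$, so \eqref{defect} applies to it. Together with Proposition \ref{rigid}(1),(2), this gives
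\[\|\mathscr F(X)\|\lessapprox\varrho+L^{-2\epsilon}\|X\|\qquad\text{for }\|X\|\le L^{-5\epsilon}.\]
The map $\mathscr F$ is analytic. By Cauchy's estimate, $(1-\Ls)^{-1}\mathscr F$ is a contraction on the ball of half this radius. Its fixed point is analytic in the parameters, and satisfies $\|X\|\lessapprox\varrho$.

Since $Y$ vanishes when $z$ and $\Sigma_{\rm ext}$ do, \eqref{fixed} determines the Taylor coefficients recursively. They are therefore those of the sum of blobs. This proves (a).

For (b), the kernel of $[x_j,A_j]$ vanishes on the diagonal, and the kernel of $\Op(g^z)$ equals $w^z$ there. So \eqref{mix} bounds the difference by $\lessapprox\theta^2Q\ll\theta^{3/2}L^{-1/2}$.
\end{proof}

\section{Soft lines: proof of Proposition \ref{key}}\label{soft}
Consider the outer graphs for $\Eb[u(z_1)\otimes\bar u(z_2)]$ with $\ell\le4N$ lines. Call the blob with the two legs the \emph{root}. Each blob stands for a derivative of the kernel $M$ of Proposition \ref{blob}, with one source for each further line end. A derivative of order $j$ is bounded by Cauchy's estimate, with a factor $(Cj)^j$. Since there are at most $(C\ell)^{C\ell}$ outer graphs, these factors cost only a power of $\log L$ per line.

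In a nonzero graph, following parent slots from any vertex leads to a leg. So the outer graph has a spanning tree directed towards the root. Fix one, and \emph{cut} all other lines. This means that we write each of them as
\[L^{1/2}\int dt\int_{|q|\le Q}dq\]
of a bounded multiple of the product of two sources at time $t$. One is the potential $e^{iq\cdot x}$, and the other is the observable $e^{-iq\cdot x}$.

Estimates for sources in $L^1_t$ apply to these sources for almost all times. If both ends lie in one blob, we take the limit in which the observation comes first, in agreement with $R(t,t)=0$.

We now evaluate the tree from its leaves. Each blob other than the root sends to its parent a potential of frequency at most $Q$. This potential is $L^{1/2}$ times the density of the blob, smoothed by the symbol of the line. There are two kinds of blobs.

\begin{itemize}
\item Suppose all sources of the blob are potentials. By causality only those in the observed replica matter, and Proposition \ref{blob}(b) applies. The output is bounded in $L^\infty$ by $\theta^{3/2}$, times $\theta^{-1}\|\Phi\|_\infty$ for each tree line entering the blob, times $\theta^{-2}$ for each cut line. Recall that $w^z$ is subtracted when there is no source.
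\item Otherwise the blob contains the observing end of a cut line. We use part (a), and lose an extra $L^{1/2}\theta^{-3/2}$. We charge this loss to that cut line.
\end{itemize}
At the root we use part (a). Altogether each tree line contributes $\theta^{1/2}$, and each cut line contributes at most
\[L^{1/2}Q^3\cdot\theta^{-3}\cdot L^{1/2}\theta^{-3/2}\le\theta .\]

So the sum of these outer graphs is analytic for $|z_i|\le1+\eta$. It equals $\Op(f^{z_1z_2})+O(\theta^{1/3})$ in $|\cdot|_s$, and its Taylor coefficients are $\Eb[u_n\otimes\bar u_{n'}]$ for $n,n'\le N$. By Cauchy's estimate these are $O((1+\eta)^{-n-n'})$. Their sum over $n,n'\le N$ differs negligibly from the value at $z_1=z_2=1$. This proves the first bound in \eqref{key2}.

Next insert an observable $\langle u(z_3),Bu(z_4)\rangle$, where $|B|_s\lesssim1$ and $B$ has transfer at most $q_0$. If it lies in the root, it is one more source and costs $\theta^{-1}$. Otherwise, regard its blob as a second root, with value $\mathrm{tr}(BM^{cc})=O(L^3\|M\|)$. We then use a spanning forest of two trees, and at least one line is cut.

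Hence the covariance of $u\otimes\bar u$ with the observable is $O(L^3\theta^{1/2})$ in $|\cdot|_s$. Taking for $B$ a negligible modification of $\Op(\varphi)$ gives the variance bound in \eqref{key2}. Taking $B=\Pi_m\Pi_m^*$ and extracting coefficients gives
\[\Eb\|\Pi_m^*u_n\|_2^4\lesssim L^6(1+\eta)^{-4n}\jb m^{-s}.\]
As $s$ is arbitrary, this is the first bound in \eqref{key1}.

Finally, force two replicas at time $t'$ by $\Pi_m\xi'$, where $\xi'$ is an independent white noise. To first order, their cross covariance is described by one extra $pp$ source, of norm $O(\jb m^s)$. The blob containing it is estimated by part (a), at a loss of at most $L$. So
\[\Eb\|\Pi_{m'}^*J_n\Pi_m\|^2\lesssim L^5(1+\eta)^{-2n}\jb m^s\jb{m'}^{-s}.\]
Use this with $2s+10$ in place of $s$, and sum over $m$ and $m'$. This gives the second bound in \eqref{key1}.\qed

\section{The endgame}\label{endgame}
The response $J$ loses derivatives in \eqref{key1}. We compensate with an a priori bound, proved by the modified energy method \cite{PTV}.

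\begin{lem}\label{growth}
Suppose that $\|u(0)\|_{\Hc^{50}}\le L^C$, and that $\|u\|_{\Hc^{10}}\le L^C$ on $[0,t]$. Then $\|u\|_{\Hc^{50}}\le L^{C'}$ on $[0,t]$, where $C'$ depends only on $C$.
\end{lem}
\begin{proof}
We induct on the number of derivatives. If $v$ is a derivative of the next order, then
\[i\partial_tv=\tfrac L2|D|^2v+L^{1/2}(2|u|^2v+u^2\bar v)+O_{L^2}(L^C).\]
Therefore $\frac d{dt}\|v\|_2^2=2L^{1/2}\,\mathrm{Im}\int u^2\bar v^2+O(L^C\|v\|_2)$. Integrating by parts, we also have
\[\frac d{dt}\int\bar u^2\,v\,\jb D^{-2}v=-iL\int\bar u^2v^2+O\big(L^C(1+\|v\|_2)\big).\]
So the quantity $\|v\|_2^2+2L^{-1/2}\,\mathrm{Re}\int\bar u^2v\jb D^{-2}v$ has derivative $O(L^C(1+\|v\|_2))$. Its second term has the same bound. This controls $\|u\|_{H^{50}}$.

For the weight, with $\sigma=50$, interpolation gives
\[\frac d{dt}\|\jb x^\sigma u\|_2^2\lesssim L\|\jb x^\sigma u\|_2^{2-1/\sigma}\|u\|_{H^\sigma}^{1/\sigma}.\qedhere\]
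\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{key1} and Markov's inequality, there is an event of probability at least $1-L^{-100}$ on which $\|u_\ini\|_{\Hc^{50}}\le L^C$ and, for all $n\le N$,
\[\|u_n\|_{L^4_t\Hc^{50}}+\|J_n\|_{L^2_{t,t'}(\Hc^{20}\to\Hc^{10})}\le L^C\rho^{n/8}.\]
By \eqref{series} and \eqref{resp}, the same bounds hold uniformly in $t$, with larger $C$ and $\rho<1$. We work on this event.

Let $F=F_1$, $F'=F'(u_\app)$ and $J_\app=\sum_{n\le N}J_n$. Since $\rho^{N}$ is negligible, $u_\app$ solves \eqref{series} at $z=1$ up to a negligible error. Likewise $J_\app-R-J_\app F'R$ is negligible as an operator from $L^\infty_t\Hc^{20}$ to $L^\infty_t\Hc^{10}$.

Let $v=u-u_\app$, and consider an interval starting at $0$ on which $\|v\|_{\Hc^{10}}\le1$. By Lemma \ref{growth}, $\|v\|_{\Hc^{50}}\le L^C$ there. Hence, for any fixed $A$,
\[v-RF'v=h,\qquad\|h\|_{L^\infty\Hc^{20}}\le L^C\|v\|_{L^\infty\Hc^{20}}^2+L^{-A}.\]
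Apply $1+J_\app F'$ to this equation, and use $\|v\|_{\Hc^{20}}\le L^C\|v\|_{\Hc^{10}}^{3/4}$. We obtain
\[\|v\|_{L^\infty\Hc^{10}}\le L^C\|v\|_{L^\infty\Hc^{10}}^{3/2}+L^{C-A},\]
with $C$ independent of $A$. The function $v$ is continuous and initially negligible. So it is negligible on all of $[0,\tau]$.

Off the event, we use conservation of mass for $u$ and the fourth moment bound \eqref{key1} for $u_\app$. By Cauchy--Schwarz, the contribution to $\Eb\|u\|_2^2$ and $\Eb\|u_\app\|_2^2$ is $O(L^{-10})$.

Thus \eqref{key2} gives the first assertion of the theorem. The operator $\Op(\varphi)$ has trace norm $O(L^3)$, and
\[L^{-3}\,\mathrm{tr}\big(\Op(\varphi)\Op(f)\big)=\int\varphi f\,dy\,dk+O(L^{-1}).\]
So \eqref{key2} also gives the second assertion, with error $O(\theta^{1/8})=O(\alpha^{1/4000})$.
\end{proof}

\end{document}
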